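\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfv}{\mathsf v}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfM}{\mathsf M}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
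\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The KPZ equation and the Airy line ensemble]{A random matrix model for the KPZ equation and a multi-point identity with the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a single point, the law of the narrow wedge solution to the KPZ equation is given by a multiplicative statistic of the Airy point process. We extend this identity to the whole spatial profile. At every finite time, the exponential of the solution is equal in law, as a process, to a weighted sum of exponentials of the curves of the Airy line ensemble, with weights given by an explicit linear diffusion. The identity comes from a triangular matrix Brownian motion whose squared singular values are exponentials of Dyson's Brownian motion. We prove that a quadratic form of this matrix converges to the solution of the stochastic heat equation, jointly in space and time. As an application, we couple the KPZ height at a large time $T$ with $T^{1/3}$ times the Airy$_2$ process so that the two differ by one independent Gumbel variable, up to an error that is exponentially small in $T^{1/3}$.
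\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random matrices and one-dimensional random growth have the same limit laws. The distribution that Tracy and Widom found for the top eigenvalue of the Gaussian Unitary Ensemble (GUE) \cite{TW} also governs longest increasing subsequences \cite{BDJ}. The Airy$_2$ process, which is the limit of the top curve of Dyson's Brownian motion, also describes the profile of a growing droplet \cite{PS}. For solvable models at zero temperature there is a structural reason for this. Before any limit is taken, the interface is the top curve of a system of non-intersecting paths of random matrix type.

For the Kardar--Parisi--Zhang (KPZ) equation the known link is much thinner. Its one-point distribution with narrow wedge data was computed in \cite{ACQ,CLR,Dot,SS}. Borodin and Gorin \cite{BG} recognized the result as a multiplicative statistic of the Airy point process, and Gorin and Sodin \cite{GoSo} interpreted it as the limiting law of an entry of a high power of a random matrix. Ghosal and Silva \cite{GS} proved that this statistic is the universal limit of multiplicative statistics of Hermitian matrix models, and described the associated ensembles by the integro-differential Painlev\'e II equation. Random matrices therefore know the value of the KPZ solution at one point, at any finite time.

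Identities of this kind are now known for several growth models \cite{Bor,BO,IMS}. They are the starting point for the analysis of lower tails \cite{CG,CC,CMR,GS2}, and they have led to further universality theorems \cite{MSZ}. All of them concern the height at one point, and they are obtained from exact formulas or from algebraic structure that is specific to one point. The question they raise is whether the KPZ equation itself, as a random function, is an object of random matrix theory. We are not aware of an answer even for two points. The replica formulas of \cite{PrS,ISS} rely on an approximation that is intended for large time. Rigorous results linking the spatial profile to the Airy$_2$ process \cite{QS,Vir,AH,Wu} concern the limit of infinite time and do not come with a rate.

In this paper we answer the question affirmatively. We exhibit a Brownian motion on triangular matrices with the following two properties. For each corner of the matrix, the logarithms of the squared singular values form exactly Dyson's Brownian motion. Moreover, the squared length of the image of one Gaussian vector, seen as a function of the size of the corner and of the Brownian time, converges to the exponential of the KPZ solution as a function of time and space.

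Taking the limit of the spectral decomposition, we obtain an exact identity at every finite time $T$ between the spatial profile of the KPZ equation and the Airy line ensemble. Besides the eigenvalues, the identity involves the components of the eigenvectors. At one point these components are independent Gaussians, and integrating them out gives the multiplicative statistic of \cite{BG,GS}. At several points they are correlated through an explicit diffusion. This diffusion freezes when $T$ is large, which yields a quantitative form of the convergence of the KPZ equation to the Airy$_2$ process, together with its first correction.

\section{Statement of main results}\label{sec:results}

Let $\cZ$ be the mild solution of the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_t\cZ=\tfrac12\partial_X^2\cZ+\cZ\xi,\qquad \cZ(0,\cdot)=\delta_0,
\end{equation}
where $\xi$ is space-time white noise. The narrow wedge solution to the KPZ equation is $\cH=\log\cZ$. We write $\sfp(t,X)=(2\pi t)^{-1/2}\ee^{-X^2/(2t)}$. With $\fa_1>\fa_2>\cdots$ the Airy point process, the identity of \cite{BG} reads
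\begin{equation}\label{eq:BG}
\E\exp\left(-u\,\ee^{T/12}\cZ(2T,0)\right)=\E\prod_{k\ge1}\frac1{1+u\,\ee^{T^{1/3}\fa_k}},\qquad u\ge0.
\end{equation}

Let $\cP_1>\cP_2>\cdots$ be the parabolic Airy line ensemble \cite{PS,CH}, normalized so that $(\cP_k(x)+x^2)_k$ is the Airy point process for each $x$. For $T>0$ we set
\begin{equation}\label{eq:ell}
\ell_k(X)=T^{1/3}\,\cP_k\!\left(\frac{X}{2T^{2/3}}\right),\qquad X\in\R.
\end{equation}

The eigenvector components are introduced in the next definition. A standard complex Gaussian $g$ is rotation invariant with $\E|g|^2=1$, and a standard complex Brownian motion has such increments over unit intervals.

\begin{definition}\label{def:flow}
An \emph{environment} on an interval $I$ is a finite or infinite family of continuous functions $\ell_1>\ell_2>\cdots$ on $I$ for which $\sum_k\ee^{\ell_k}$ is locally bounded. For $j\neq k$ put
\[
\sfs_{kj}=\frac{1}{2\sinh\frac{\ell_k-\ell_j}{2}},\qquad \sfc_{kj}=\sfs_{kj}^2 .
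\]
An \emph{eigenvector flow} over $\ell$ is a family of continuous complex processes $\gamma_k$ on $I$ with the following properties.
\begin{enumerate}
\item[(i)] It is adapted to a filtration in which $W_{kj}$, $k<j$, are independent standard complex Brownian motions, and with $W_{jk}=\overline{W_{kj}}$,
\begin{equation}\label{eq:flow}
\dd\gamma_k=\sum_{j\neq k}\sfs_{kj}\,\gamma_j\,\dd W_{kj}-\frac12\sum_{j\ne k}\sfc_{kj}\,\gamma_k\,\dd X .
\end{equation}
\item[(ii)] For each $X\in I$, the $\gamma_k(X)$ are independent standard complex Gaussians.
\end{enumerate}
When $\ell$ is random, the flow is sampled conditionally on the whole of $\ell$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:identity}
Fix $T>0$. Almost surely, the eigenvector flow over the environment \eqref{eq:ell} exists and is unique in law. Moreover,
\begin{equation}\label{eq:identity}
\left(\ee^{T/12}\cZ(2T,X)\right)_{X\in\R}\ \overset{\mathrm{law}}{=}\
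\left(\sum_{k\ge1}|\gamma_k(X)|^2\exp\left[T^{1/3}\cP_k\!\left(\frac{X}{2T^{2/3}}\right)\right]\right)_{X\in\R}
\end{equation}
as random continuous functions. The series converges locally uniformly, almost surely.
\end{theorem}

The weights $w_k=|\gamma_k|^2$ have standard exponential marginals. Given $\ell$, they evolve with the generator
\[
\sum_{j<k}\sfc_{jk}\left[w_jw_k(\partial_j-\partial_k)^2+(w_k-w_j)(\partial_j-\partial_k)\right],
\]
which is the Brownian energy process of \cite{GKRV} with conductances $\sfc_{jk}(X)$. Thus the KPZ profile at finite time is obtained by placing independent exponential energies on the Airy curves and letting nearby curves exchange them.

Since \eqref{eq:flow} is linear, the Gaussian variables can be integrated out. The next statement uses the fundamental solution $U$ of \eqref{eq:flow}, which is constructed in Proposition~\ref{prop:wellposed}.

\begin{corollary}\label{cor:laplace}
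Fix $T>0$ and $X_1<\dots<X_m$. Let $U$ be the fundamental solution with $U(X_1)=I$, and set $\Pi(X)=U(X)^*\diag(\ee^{\ell_k(X)})U(X)$. This is a positive trace class operator with nonzero eigenvalues $\ee^{\ell_k(X)}$. For $u_1,\dots,u_m\ge0$,
\begin{equation}\label{eq:laplace}
\E\exp\Big(-\ee^{T/12}\sum_{i}u_i\cZ(2T,X_i)\Big)
=\E\,\frac1{\det\left(I+\sum_iu_i\Pi(X_i)\right)}
\ \ge\ \E\prod_{i,k}\frac1{1+u_i\ee^{\ell_k(X_i)}}.
\end{equation}
\end{corollary}

For $m=1$ the equality in \eqref{eq:laplace} is \eqref{eq:BG}. We use neither \eqref{eq:BG} nor any other exact formula for the KPZ equation, so we also obtain a new proof of the one-point distribution.

We now describe the matrix model. Take independent standard real Brownian motions $B_n$, standard complex Brownian motions $\beta_{nm}$, $m<n$, and standard complex Gaussians $g_n$. Let $b(\tau)$ be the infinite lower triangular matrix solving the It\^o equation
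\begin{equation}\label{eq:b}
\dd b=\dd L\;b,\qquad b(0)=I,\qquad L_{nn}=\frac{B_n}2+\frac\tau8,\qquad L_{nm}=\beta_{nm}\quad(m<n),
\end{equation}
with $L$ lower triangular. In particular $b_{nn}=\ee^{B_n/2}$. The upper left $N\times N$ corner $b_N$ evolves autonomously. With $g=(g_1,\dots,g_N)$, set
\[
P_N(\tau)=b_N(\tau)^*b_N(\tau),\qquad Z_N(\tau)=g^*P_N(\tau)g .
\]
For a large parameter $\kappa$, define
\begin{equation}\label{eq:Zkappa}
\cZ^\kappa(t,X)=\Big(\frac{\kappa}{\kappa+1}\Big)^n\ee^{-(\kappa+\frac12)\tau}Z_n(\tau),
\qquad t=\frac{2n}{\kappa^3},\quad \tau=\frac{n}{\kappa(\kappa+1)}+X,
\end{equation}
and interpolate linearly in $t$. On a given compact subset of $(0,\infty)\times\R$ this is well defined and continuous once $\kappa$ is large.

\begin{theorem}\label{thm:matrix}
\begin{enumerate}
\item[(i)] Let $\ee^{\lambda_1}\ge\dots\ge\ee^{\lambda_N}$ be the eigenvalues of $P_N$. Then $\lambda$ is Dyson's Brownian motion started from the origin. On every compact subinterval of $(0,\infty)$, the pair $(\lambda,Z_N)$ has the law of $(\lambda,\sum_k|\gamma_k|^2\ee^{\lambda_k})$, where $\gamma$ is the eigenvector flow over $\lambda$.
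\item[(ii)] As $\kappa\to\infty$, the field $\cZ^\kappa$ converges in law to $\cZ$, uniformly on compact subsets of $(0,\infty)\times\R$.
\end{enumerate}
\end{theorem}

Here Dyson's Brownian motion is the eigenvalue process of a Hermitian Brownian motion $W$ with $\E|W_{jk}(\tau)|^2=\tau$. The statement about $\lambda$ in part (i) is due to Bougerol and Jeulin \cite{BJ}, see also \cite{ABJ}. Part (i) gives
\[
\E\,\ee^{-uZ_N(\tau)}=\E\prod_{k\le N}\big(1+u\ee^{\lambda_k(\tau)}\big)^{-1},
\]
which is the statistic studied in \cite{GS} for a quadratic potential and a linear function $Q$. Part (ii) shows that this statistic is the one-point Laplace transform of a field which converges to the entire solution of \eqref{eq:SHE}.

The limit does not depend on the eigenvalue model that underlies the flow.

\begin{theorem}\label{thm:universal}
Fix $T>0$ and a compact interval $I$. Let $\ell^N$ be random environments on $I$ with $N$ curves, and $\gamma^N$ their eigenvector flows. Assume that
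\begin{enumerate}
\item[(a)] for each $M$, the curves $(\ell^N_k)_{k\le M}$ converge in law to the first $M$ curves in \eqref{eq:ell}, uniformly on $I$;
\item[(b)] the tail $\sum_{k>M}\ee^{\ell^N_k(X)}$ for each $X\in I$, and also its integral over $I$, tend to zero in probability as $N\to\infty$ and then $M\to\infty$.
\end{enumerate}
Then $\sum_k|\gamma_k^N|^2\ee^{\ell_k^N}$ converges to $\ee^{T/12}\cZ(2T,\cdot)$ in the sense of finite-dimensional distributions on $I$.
\end{theorem}

Our last result concerns large times. For each $T$, the identity \eqref{eq:identity} puts $\cH(2T,\cdot)$ and $\cP$ on one probability space.

\begin{theorem}\label{thm:largetime}
Under this coupling, set
\[
D_T(x)=\cH(2T,2T^{2/3}x)+\frac T{12}-T^{1/3}\cP_1(x).
\]
\begin{enumerate}
\item[(i)] There is an absolute constant $C$ with $\E|D_T(x)|\le C$ for all $T\ge1$ and $x\in\R$.
\item[(ii)] Fix $L>0$ and let $\delta=\min_{|x|\le L}(\cP_1(x)-\cP_2(x))>0$. There is a standard exponential variable $E_T$, independent of $\cP$, for which
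\[
\lim_{T\to\infty}\PP\Big(\sup_{|x|\le L}\left|D_T(x)-\log E_T\right|\le\ee^{-\delta T^{1/3}/3}\Big)=1 .
\]
\end{enumerate}
\end{theorem}

Dividing by $T^{1/3}$, we recover the convergence of the KPZ equation to the Airy$_2$ process \cite{QS,Vir,AH}. Part (i) gives the rate $T^{-1/3}$ in Wasserstein distance for all finite-dimensional distributions, uniformly in the positions of the points. This rate is optimal, because $\E D_T(x)$ tends to minus Euler's constant, see Section~\ref{sec:prooflarge}. Part (ii) concerns the height before any rescaling. Across a window of width $T^{2/3}$, where the height varies by $T^{1/3}$, its increments agree with those of $T^{1/3}\cP_1$ up to an exponentially small error.

\section{About the method: obstacles and extensions}

\subsection{The main obstacles}
The obvious candidate for a dynamical version of \eqref{eq:BG} is $g^*\ee^{W(\tau)}g$, with $W$ a Hermitian Brownian motion. It has the right one-point law but the wrong local behavior. The KPZ profile is locally Brownian, so a candidate $Z$ should have bracket $Z^2\dd X$. If the curves are locally Brownian and the weights are exchanged at rates $\sfc_{jk}$, the bracket of $Z=\sum w_k\ee^{\ell_k}$ has density
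\[
\sum_kw_k^2\ee^{2\ell_k}+2\sum_{j<k}\sfc_{jk}\left(\ee^{\ell_j}-\ee^{\ell_k}\right)^2w_jw_k .
\]
This equals $Z^2$ for all $w$ only for the rates in Definition~\ref{def:flow}. The eigenvectors of $W$ have instead the rates $(\ell_j-\ell_k)^{-2}$ of the flow studied by Bourgade and Yau \cite{BY}.

The hyperbolic rates do occur for the invariant Brownian motion on positive definite matrices \cite{NRW}, but its eigenvalues do not form Dyson's Brownian motion. A Doob transform corrects the eigenvalues and leaves the eigenvectors untouched. The result is the infinite Brownian loop of \cite{ABJ}, and \eqref{eq:b} realizes it up to a random rotation.

The second task is to find the stochastic heat equation in this model. We do so without diagonalizing. Because $b$ is triangular, the quadratic forms of successive corners satisfy a closed system,
\begin{equation}\label{eq:system}
\dd(Z_n-Z_{n-1})=\tfrac12(Z_n+Z_{n-1})\,\dd\tau+\sqrt{Z_n^2-Z_{n-1}^2}\;\dd\widetilde B_n ,
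\end{equation}
with independent Brownian motions $\widetilde B_n$. With $n$ as the time variable, the drift is a discrete heat equation. The brackets telescope in $n$, which identifies the noise as $\cZ\xi$ in the limit. We then conclude with a martingale problem, following the strategy of Bertini and Giacomin \cite{BeGi}.

The third task is to define the flow over infinitely many curves. Deep curves are close to each other and exchange energy at high rates, so one has to rule out an influence from infinity. We reduce this to a capacity estimate. The estimate is borderline, in the same way as the recurrence of a planar random walk.

\subsection{Directions not pursued here}
Theorem~\ref{thm:identity} concerns narrow wedge data at one time. Theorem~\ref{thm:matrix}(ii) covers several times, but we do not identify the joint limit of the spectra of different corners. We also do not reduce \eqref{eq:laplace} to a deterministic Fredholm determinant when $m\ge2$.

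Two variations look promising, and we prove nothing about them. A nonzero boundary function $Z_0$ in \eqref{eq:system} should produce general initial data. Replacing $g$ by several Gaussian vectors should produce a Hermitian version of the matrix stochastic heat equation of Krajenbrink and Le Doussal \cite{KLD}, which is related to the matrix polymers of O'Connell \cite{OC}. The form of the noise in those two works was one of the ideas that led us to \eqref{eq:b}.

\subsection{Plan of the paper}
Section~\ref{sec:flow} treats the flow in a deterministic environment, and Section~\ref{sec:airy} verifies the required estimate for the Airy line ensemble. The two parts of Theorem~\ref{thm:matrix} are proved in Sections~\ref{sec:spectral} and~\ref{sec:SHE}. The other main results are derived in Section~\ref{sec:proofs}, and two technical lemmas are postponed to Section~\ref{sec:technical}. Throughout, $C$ and $c$ are positive constants that may change from line to line. For a random variable, $\|\cdot\|_q$ denotes the $L^q(\PP)$ norm.

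\section{The eigenvector flow in a fixed environment}\label{sec:flow}

In this section $\ell$ is deterministic and $I=[X_0,X_1]$. For $j\le M<k$ we have
\begin{equation}\label{eq:ratetail}
\sfc_{jk}=\frac{\ee^{\ell_k-\ell_j}}{(1-\ee^{\ell_k-\ell_j})^2}\le\frac{\ee^{-\ell_M}}{(1-\ee^{\ell_{M+1}-\ell_M})^2}\;\ee^{\ell_k}.
\end{equation}
Hence $\sum_{j\ne k}\sfc_{kj}$ is bounded on $I$ for each $k$, and the sums in \eqref{eq:flow} converge in $L^2$. Doob's inequality shows that any flow satisfies
\begin{equation}\label{eq:doob}
\Big\|\sup_{X\in I}|\gamma_k(X)-\gamma_k(X_0)|\Big\|_2\le2R_k^{1/2}+\frac{R_k}2,\qquad R_k=\int_I\sum_{j\ne k}\sfc_{kj}\,\dd X .
\end{equation}

Consider the system formed by the first $M$ curves only. The matrix $\dd A=(\sfs_{kj}\dd W_{kj})$, with zero diagonal, is skew-Hermitian, and \eqref{eq:flow} reads $\dd\gamma=(\dd A+\frac12\dd A\,\dd A)\gamma$. Its fundamental solution $U^M(X)$, with $U^M(X_0)=I$, is therefore unitary. If $g$ is a standard Gaussian vector independent of the increments of $W$, then $U^Mg$ is an eigenvector flow. This settles existence and uniqueness for finite environments.

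To compare a flow with its truncations we use the Dirichlet form
\[
\cE_X(\chi)=\sum_{j<k}\sfc_{jk}(X)(\chi_j-\chi_k)^2 .
\]

\begin{lemma}\label{lem:trunc}
Let $\gamma$ be a flow over an environment with at least $M$ curves, and set $\gamma^M(X)=U^M(X)(\gamma_j(X_0))_{j\le M}$, with the same Brownian motions. Let $\chi:\N\to[0,1]$ be supported in $\{1,\dots,M\}$, with $\chi_k=1$. Then
\[
\sup_{X\in I}\E|\gamma_k(X)-\gamma_k^M(X)|^2\le\Big(2\int_I\cE_X(\chi)\,\dd X\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $i\le M$ let $m_i(X)=\re\E\,\gamma_i(X)\overline{\gamma_i^M(X)}$. The expectation to be bounded equals $2(1-m_k(X))$. In It\^o's product rule the stochastic integrals are true martingales, by \eqref{eq:doob} and the Burkholder--Davis--Gundy (BDG) inequality. We obtain $m'=-\mathsf Am$ and $m(X_0)=(1,\dots,1)$, where
\[
(\mathsf Af)_i=\sum_{j\le M,\,j\neq i}\sfc_{ij}(f_i-f_j)+\frac12\sum_{j>M}\sfc_{ij}f_i .
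\]
The matrix $\mathsf A=\mathsf A(X)$ is symmetric and nonnegative definite, and $\langle\mathsf A\chi,\chi\rangle\le\cE_X(\chi)$. Its off-diagonal entries are nonpositive, so the evolution preserves the componentwise order.

Let $f$ solve $f'=-\mathsf Af$ with $f(X_0)=\chi$. Then $m\ge f$, and
\[
\frac{\dd}{\dd X}|f-\chi|^2=-2\left\langle\mathsf A\left(f-\tfrac\chi2\right),f-\tfrac\chi2\right\rangle+\frac12\langle\mathsf A\chi,\chi\rangle\le\frac12\cE_X(\chi).
\]
Therefore $1-m_k\le|\chi_k-f_k|\le(\frac12\int_I\cE_X(\chi)\dd X)^{1/2}$.
\end{proof}

Call an infinite environment \emph{recurrent} if, for every compact interval $I$ in its domain and every $k$, the infimum of $\int_I\cE_X(\chi)\dd X$ over finitely supported $\chi:\N\to[0,1]$ with $\chi_k=1$ is zero.

\begin{prop}\label{prop:wellposed}
Over a recurrent environment on $\R$, the eigenvector flow exists and is unique in law. For $X\ge X_0$, the rows of $U^M(X)$ converge in $L^2(\PP;l^2(\N))$ to the rows of a matrix $U(X)$ with $U(X)U(X)^*=I$. This matrix is independent of $\gamma(X_0)$, and $\gamma(X)=U(X)\gamma(X_0)$.
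\end{prop}

\begin{proof}
Let $g$ be an infinite standard Gaussian vector independent of $W$, and $\gamma^M=U^M(g_j)_{j\le M}$. Apply Lemma~\ref{lem:trunc} to the environment of the first $M'\ge M$ curves, whose Dirichlet form is at most $\cE_X$. By recurrence, $\gamma_k^M(X)$ is Cauchy in $L^2$, uniformly on $I$.

The quantity $\E|\gamma_k^M-\gamma_k^{M'}|^2$ is also the mean square distance between the $k$-th rows of $U^M$ and $U^{M'}$. So the rows converge, and the limiting rows are orthonormal and independent of $g$. The limit $\gamma=Ug$ thus has standard Gaussian marginals. Since $\sum_j\sfc_{kj}$ is bounded on $I$, dominated convergence allows us to pass to the limit in both integrals in \eqref{eq:flow}. This also provides a continuous version of $\gamma$.

Conversely, by Lemma~\ref{lem:trunc} any flow is the $L^2$ limit of $U^M(\gamma_j(X_0))_{j\le M}$. Its law on $[X_0,\infty)$, jointly with the increments of $W$, is therefore determined. In particular these laws are consistent as $X_0\to-\infty$, which gives existence and uniqueness on $\R$.
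\end{proof}

\section{Bounds on the Airy environment}\label{sec:airy}

We use the following known facts.
\begin{enumerate}
\item[(A1)] The curves $\cP_k$ are continuous and strictly ordered. If $\lambda$ is Dyson's Brownian motion with $N$ particles started from the origin, then
\[
N^{1/6}\left(\lambda_k(1+2xN^{-1/3})-2\sqrt N-2xN^{1/6}\right)\longrightarrow\cP_k(x)
\]
in law, jointly in $k$ and locally uniformly in $x$ \cite{CH,DV}.
\item[(A2)] For each $L$, almost surely $\sup_{|x|\le L}|\cP_k(x)-\cP_k(0)|$ grows at most like a power of $\log k$. This follows from the modulus of continuity for all lines proved in \cite{DV}.
\item[(A3)] The Airy point process is determinantal with the projection kernel $K(x,y)=\langle A_x,A_y\rangle$, where $A_x=\ai(x+\cdot)\in L^2(0,\infty)$. Its reduced Palm measure at two points is determinantal, with kernel $K$ minus a projection of rank two \cite{ST}. For both processes, the number of points in an interval bounded from below is a sum of independent Bernoulli variables \cite{HKPV}.
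\end{enumerate}

Put $\varrho(x)=K(x,x)$ and $r(x)=(1+\max(-x,0))^{1/2}$. The asymptotics of the Airy function give
\begin{equation}\label{eq:airybounds}
\varrho(x)\le Cr(x),\qquad \int_x^\infty\ai'(s)^2\dd s\le Cr(x)^3,\qquad c\,r(x)^3\le1+\int_x^\infty\varrho\le Cr(x)^3 .
\end{equation}
More precisely, $\int_x^\infty\varrho\sim\frac2{3\pi}|x|^{3/2}$ as $x\to-\infty$. By (A3) and the Borel--Cantelli lemma, $\fa_k/k^{2/3}\to-(3\pi/2)^{2/3}$ almost surely. With (A2) we get, almost surely,
\begin{equation}\label{eq:depth}
\sup_{|x|\le L}\cP_k(x)\le-k^{2/3}\quad\text{for all large }k .
\end{equation}
In particular \eqref{eq:ell} is an environment.

\begin{lemma}\label{lem:capacity}
Fix $T>0$ and let $\sfc(d)=(2\sinh(T^{1/3}d/2))^{-2}$. There is $C=C(T)$ such that for all $M\ge2$,
\[
\E S_M\le C\log M,\qquad S_M=\sum_{j\le M}\frac1{j^2}\sum_{k>j}(k-j)^2\,\sfc(\fa_j-\fa_k).
\]
\end{lemma}

\begin{proof}
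Let $\varrho_2$ be the two-point function, $\E^{x,y}$ the reduced Palm expectation, and $n(y,x)$ the number of points in $(y,x)$. Writing $d=x-y$,
\[
\E S_M=\iint_{y<x}\varrho_2(x,y)\,\sfc(d)\;\E^{x,y}\left[\frac{(1+n(y,x))^2}{(1+n(x,\infty))^2}\mathbf 1_{\{1+n(x,\infty)\le M\}}\right]\dd x\,\dd y .
\]
A sum $n$ of independent Bernoulli variables satisfies $\E(1+n)^q\le C_q(1+\E n)^q$ for every real $q$, by Chernoff's bounds. By (A3) and \eqref{eq:airybounds},
\[
\E^{x,y}n(y,x)\le Cr(y)d,\qquad \E^{x,y}n(x,\infty)\ge\int_x^\infty\varrho-2 .
\]
The indicator is at most $\min(1,M/(1+n(x,\infty)))$. The Cauchy--Schwarz inequality then bounds the Palm expectation by
\[
C(1+r(y)d)^2\min\left(r(x)^{-6},Mr(x)^{-9}\right).
\]

Next, $\varrho_2(x,y)$ is the Gram determinant of $A_x$ and $A_y$. By \eqref{eq:airybounds},
\[
\varrho_2(x,y)\le\|A_x\|^2\min\left(\|A_y\|^2,\|A_y-A_x\|^2\right)\le C\varrho(x)r(y)\min\left(1,r(y)^2d^2\right).
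\]
Consequently $\varrho_2(x,y)(1+r(y)d)^2\le C\varrho(x)r(y)^3d^2$. We also have $d^2\sfc(d)\le C\ee^{-cd}$ and $r(y)\le r(x)(1+d)^{1/2}$. Integrating over $y$, and then substituting $u=r(x)^2$ for $x<0$, we find
\[
\E S_M\le C\int_\R\varrho(x)\min\left(r(x)^{-3},Mr(x)^{-6}\right)\dd x\le C+C\int_1^\infty\min\left(u^{-1},Mu^{-5/2}\right)\dd u .
\]
The right-hand side is at most $C\log M$.
\end{proof}

\begin{prop}\label{prop:airy}
Fix $T>0$ and a compact interval $I$, and let $\chi^M_j=\min\{1,(2-2\log j/\log M)_+\}$. For the environment \eqref{eq:ell},
\begin{equation}\label{eq:energy}
\E\int_I\cE_X(\chi^M)\,\dd X\le\frac{C}{\log M},\qquad \E\sum_kk^{-3}R_k<\infty .
\end{equation}
Almost surely, this environment is recurrent and $\sum_k\sup_I|\gamma_k|^2\ee^{\ell_k}<\infty$.
\end{prop}

\begin{proof}
For every $X$, the gaps of $\ell(X)$ have the law of the gaps of $T^{1/3}\fa$. For $j<k$ we have $|\chi_j^M-\chi_k^M|\le2(k-j)/(j\log M)$, and the difference vanishes if $j\ge M$. Thus $\E\cE_X(\chi^M)\le4\E S_M/\log^2M$, which gives the first bound. The second follows from
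\[
\sum_kk^{-3}\sum_{j\ne k}\sfc(\fa_j-\fa_k)\le2\sum_jj^{-3}\sum_{k>j}\sfc(\fa_j-\fa_k)\le C\sum_{i\ge1}2^{-i}S_{2^i}.
\]
Since $\chi^M_k=1$ for $k\le\sqrt M$, Fatou's lemma and the first bound give recurrence. By \eqref{eq:doob} and the second bound, $\E[\sup_I|\gamma_k|^2\mid\ell]=O(k^6)$ almost surely. Together with \eqref{eq:depth} this proves the last claim.
\end{proof}

\section{The spectral decomposition of the matrix model}\label{sec:spectral}

In this section we prove Theorem~\ref{thm:matrix}(i). Fix $N$ and $0<\tau_1<\tau_2$, and drop the index $N$ from $b$ and $P$.

\subsection{A change of measure}
Let $W$ be the Hermitian Brownian motion with $W_{nn}=B_n$ and $W_{nm}=\beta_{nm}$ for $m<n$, and let $\rho_n=\frac{N+1}2-n$. We have $\dd L+\dd L^*=\dd W+\frac14I\dd\tau$ and $\dd L^*\dd L=\diag(\frac14+N-n)\dd\tau$. Hence
\[
\dd P=b^*\left(\dd W+\diag(\rho)\,\dd\tau+\tfrac N2I\,\dd\tau\right)b .
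\]
Let $\QQ$ be the measure under which $W+\tau\diag(\rho)$ is a Hermitian Brownian motion on $[0,\tau_2]$. By Girsanov's theorem,
\[
\frac{\dd\PP}{\dd\QQ}=\exp\Big(\sum_n\rho_nB_n(\tau_2)+\frac{|\rho|^2\tau_2}2\Big).
\]
As $b$ is lower triangular, the lower right $k\times k$ minor of $P$ is $\mathsf m_k(P)=\exp(B_{N-k+1}+\dots+B_N)$. The density is thus a function of $P(\tau_2)$ alone:
\begin{equation}\label{eq:density}
\frac{\dd\PP}{\dd\QQ}=\ee^{|\rho|^2\tau_2/2}\,\Psi(P(\tau_2)),\qquad\Psi(P)=(\det P)^{\frac{N-1}2}\prod_{k=1}^{N-1}\mathsf m_k(P)^{-1}.
\end{equation}

\subsection{The invariant diffusion}
By the polar decomposition of $b$ and the unitary invariance of Hermitian Brownian motion, under $\QQ$ we have
\begin{equation}\label{eq:invariant}
\dd P=P^{1/2}\,\dd W'\,P^{1/2}+\tfrac N2P\,\dd\tau,\qquad P(0)=I,
\end{equation}
with another Hermitian Brownian motion $W'$. The coefficients are smooth and elliptic on the cone of positive definite matrices. So the law of the process is invariant under unitary conjugation, and $P(\tau_1)$ has simple spectrum almost surely.

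Let $v_k$ be orthonormal eigenvectors of $P$ and $\dd W''_{jk}=v_j^*\dd W'v_k$, which defines one more Hermitian Brownian motion. The martingale part of $v_j^*\dd P\,v_k$ is $\ee^{(\lambda_j+\lambda_k)/2}\dd W''_{jk}$. Second order perturbation theory, as in \cite{NRW,BY}, shows that for a suitable choice of phases
\begin{align}
\dd\lambda_k&=\dd W''_{kk}+\frac12\sum_{j\ne k}\coth\frac{\lambda_k-\lambda_j}2\,\dd\tau,\label{eq:coth}\\
\dd v_k&=\sum_{j\ne k}\sfs_{kj}v_j\,\dd W''_{jk}-\frac12\sum_{j\neq k}\sfc_{kj}v_k\,\dd\tau,\label{eq:vectors}
\end{align}
for $\tau\ge\tau_1$. Here $\sfs_{kj}=\ee^{(\lambda_j+\lambda_k)/2}/(\ee^{\lambda_k}-\ee^{\lambda_j})$, in agreement with Definition~\ref{def:flow}. The drift in \eqref{eq:coth} differs from Dyson's drift by a bounded function, so the eigenvalues do not collide.

The path $\lambda$ is a function of the past up to $\tau_1$ and of the diagonal of $W''$. It is therefore independent of the off-diagonal increments of $W''$ after $\tau_1$. Put $\gamma_k=v_k^*g$. By \eqref{eq:vectors}, $\gamma$ solves \eqref{eq:flow}, and its marginals are standard Gaussian because $g$ is independent of $P$. We conclude that under $\QQ$, given $\lambda$, the process $\gamma$ is the eigenvector flow over $\lambda$. Moreover $g^*Pg=\sum_k|\gamma_k|^2\ee^{\lambda_k}$.

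\subsection{Averaging the density}
Let $O$ be an independent Haar unitary matrix. Replacing $P$ by $OPO^*$ does not change the law of $(\lambda,g^*Pg)$. By \eqref{eq:density} and the invariance of $\QQ$, the law of $OPO^*$ under $\PP$ has density $\ee^{|\rho|^2\tau_2/2}\,\E_O\Psi(O^*P(\tau_2)O)$ with respect to the law of $P$ under $\QQ$.

This average is a case of the Gelfand--Naimark integral, and can be evaluated as follows. Write $\Delta(x)=\prod_{j<k}(x_j-x_k)$. The eigenvalues of the nested corners of $O^*PO$ are uniformly distributed on the Gelfand--Tsetlin polytope with top row $\ee^\lambda$, whose volume is $\Delta(\ee^\lambda)/\prod_{j<N}j!$ \cite{Bar}. Taking logarithms of all coordinates maps this polytope onto the one with top row $\lambda$, with Jacobian $\prod_{k<N}\mathsf m_k^{-1}$. Hence
\[
\E_O\Psi(O^*PO)=(\det P)^{\frac{N-1}2}\frac{\Delta(\lambda)}{\Delta(\ee^\lambda)}=\prod_{j<k}\frac{\lambda_j-\lambda_k}{2\sinh\frac{\lambda_j-\lambda_k}2}=:\phi(\lambda).
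\]

The averaged density depends on $\lambda$ only, so the conditional law of $\gamma$ given $\lambda$ is the same as under $\QQ$. As $\tau_2$ is arbitrary, the density process is $\ee^{|\rho|^2\tau/2}\phi(\lambda(\tau))$. Girsanov's theorem adds $\partial_k\log\phi$ to the drift in \eqref{eq:coth}, which turns it into $\sum_{j\neq k}(\lambda_k-\lambda_j)^{-1}$.

Thus $\lambda$ solves Dyson's equation on $(0,\tau_2]$ and tends to the origin as $\tau\downarrow0$. The Euclidean distance between two solutions of this equation with the same noise is nonincreasing, so $\lambda$ is Dyson's Brownian motion started from the origin. This proves Theorem~\ref{thm:matrix}(i).\qed

\section{Asymptotic analysis of the matrix model}\label{sec:SHE}

In this section we prove Theorem~\ref{thm:matrix}(ii).

\subsection{A discrete stochastic heat equation}
Let $y=bg$, so that $Z_n=|y_1|^2+\dots+|y_n|^2$ and $Z_0=0$. By \eqref{eq:b},
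\begin{equation}\label{eq:y}
\dd y_n=y_n\left(\tfrac12\dd B_n+\tfrac18\dd\tau\right)+\sum_{m<n}y_m\,\dd\beta_{nm},\qquad y_n(0)=g_n .
\end{equation}
It\^o's formula gives
\[
\dd|y_n|^2=\left(\tfrac12|y_n|^2+Z_{n-1}\right)\dd\tau+|y_n|^2\dd B_n+2\re\sum_{m<n}\overline{y_n}\,y_m\,\dd\beta_{nm}.
\]
The martingale parts are orthogonal for different $n$, and their brackets have density $|y_n|^4+2|y_n|^2Z_{n-1}=Z_n^2-Z_{n-1}^2$. This is \eqref{eq:system}.

Set
\[
\theta=\frac\kappa{\kappa+1},\qquad\sfv=\frac1{\kappa(\kappa+1)},\qquad F_n(\tau)=\theta^n\ee^{-(\kappa+\frac12)\tau}Z_n(\tau)\mathbf 1_{\tau\ge0},
\]
so that $\cZ^\kappa(2n/\kappa^3,X)=F_n(n\sfv+X)$. The process $Y_n=F_n-\theta F_{n-1}\ge0$ satisfies $Y_n(0)=\theta^n|g_n|^2$ and
\begin{equation}\label{eq:Y}
\dd Y_n=(\theta F_{n-1}-\kappa Y_n)\,\dd\tau+\dd\sfN_n,\qquad\dd\langle\sfN_n\rangle=\sigma_n^2\,\dd\tau,\qquad\sigma_n^2=F_n^2-\theta^2F_{n-1}^2 .
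\end{equation}
The $\sfN_n$ are orthogonal continuous martingales. Let $\mathcal G_n$ be generated by $g_1,\dots,g_n$ and the first $n$ rows of $L$ at all times. Then $F_n$ is $\mathcal G_n$-measurable. Since $\sfN_n$ is driven by row $n$ alone, it remains a martingale conditionally on $\mathcal G_{n-1}$.

Let $e_\kappa(\tau)=\ee^{-\kappa\tau}\mathbf 1_{\tau\ge0}$ and $\nu=\theta\delta_0+\theta e_\kappa(\tau)\dd\tau$. This is a probability measure with mean $\sfv$, variance $2\kappa^{-3}+O(\kappa^{-4})$ and third absolute central moment $O(\kappa^{-4})$. Solving \eqref{eq:Y}, we get
\begin{equation}\label{eq:step}
F_n=\nu*F_{n-1}+\theta^n|g_n|^2e_\kappa+e_\kappa*\dd\sfN_n .
\end{equation}
In terms of the probability densities $\pi_j=\kappa\,\nu^{*j}*e_\kappa$, iteration gives $F_n=A_n+V_n$, where
\begin{equation}\label{eq:mild}
A_n(\tau)=\frac1\kappa\sum_{m=1}^n\theta^m|g_m|^2\pi_{n-m}(\tau),\qquad
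V_n(\tau)=\frac1\kappa\sum_{m=1}^n\int_0^\infty\pi_{n-m}(\tau-s)\,\dd\sfN_m(s).
\end{equation}
Note that $\sum_{m\ge1}\theta^m=\kappa$, so $\E\int F_n\le1$.

The natural size of the kernels is
\[
h_j=\Big(\frac{\kappa^3}{j+\kappa}\Big)^{1/2}.
\]
We repeatedly use that $\kappa^{-3}\sum_{j\le n}h_j^\alpha\le C(n/\kappa^3)^{1-\alpha/2}$ for $0<\alpha<2$ and $n\geq1$. The next two lemmas are proved in Section~\ref{sec:technical}. We write $\widehat f(\omega)=\int\ee^{-\ii\omega\tau}f(\tau)\dd\tau$.

\begin{lemma}\label{lem:kernel}
For $\kappa\ge1$ and $j\ge0$, we have $\pi_j\le Ch_j$ and $|\widehat\pi_j(\omega)|^2\le C(1+\omega^2/h_j^2)^{-1}$. As $\kappa\to\infty$,
\[
\sup_{X\in\R}\left|\pi_j(j\sfv+X)-\sfp(2j/\kappa^3,X)\right|\to0,
\]
uniformly for $j/\kappa^3$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{lemma}\label{lem:moments}
Fix $q\ge2$ and $t_*>0$, and put $f_n(\tau)=\|F_n(\tau)\|_q^2$ and $s_n(\tau)=\|\sigma_n^2(\tau)\|_{q/2}$. For $\kappa$ large and $1\le n\le t_*\kappa^3$,
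\[
\int f_n\le Ch_n,\qquad\sup f_n\le Ch_n^2,\qquad\int s_n\le\frac{Ch_n}\kappa,\qquad\sup s_n\le\frac{Ch_n^2}\kappa,
\]
with $C$ depending only on $q$ and $t_*$.
\end{lemma}

Since the $\sfN_m$ are orthogonal, the BDG and Minkowski inequalities give, for deterministic functions $D_m$,
\begin{equation}\label{eq:BDG}
\Big\|\frac1\kappa\sum_m\int D_m\,\dd\sfN_m\Big\|_q^2\le\frac C{\kappa^2}\sum_m\int D_m^2\,s_m .
\end{equation}

\subsection{Tightness}
We begin with $A_n$. We have $\kappa^{-1}\sum_m\theta^m|g_m|^2\to1$ in $L^2$. The terms with $m>\kappa^{3/2}$ in \eqref{eq:mild} are exponentially small in mean, uniformly in $\tau$. For the remaining terms, both $m\sfv$ and $m/\kappa^3$ tend to zero. Lemma~\ref{lem:kernel} therefore shows that
\begin{equation}\label{eq:mean}
A_n(n\sfv+X)-\sfp(2n/\kappa^3,X)\to0,\qquad\E F_n(n\sfv+X)-\sfp(2n/\kappa^3,X)\to0,
\end{equation}
uniformly on compact subsets of $(0,\infty)\times\R$, the first limit holding in probability.

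For $V_n$, take $t_1\kappa^3\le n\le n'\le t_*\kappa^3$ and $X,X'$ with
\[
d=|X-X'|+\left((n'-n)/\kappa^3\right)^{1/2}\le1 .
\]
The increment $V_{n'}(n'\sfv+X')-V_n(n\sfv+X)$ has the form in \eqref{eq:BDG}, with
\[
D_m(s)=\pi_{n'-m}(n'\sfv+X'-s)-\pi_{n-m}(n\sfv+X-s)\mathbf 1_{m\le n}.
\]
For $m\le n$, the mean and variance of $\nu$ give $|\widehat D_m(\omega)|\le|\widehat\pi_{n-m}(\omega)|\min(2,C|\omega|d)$. By Plancherel's identity and Lemma~\ref{lem:kernel},
\[
\int D_m^2\le Cd^{1/2}h_{n-m}^{3/2},\qquad\sup|D_m|\le Ch_{n-m}.
\]
Observe that $h_j\le C$ for $j\ge n/2$. Lemma~\ref{lem:moments} then yields
\[
\kappa\int D_m^2s_m\le
\begin{cases}
Cd^{1/4}h_m^{3/2},&m\le n/2,\\
Cd^{1/2}h_{n-m}^{3/2},&n/2<m\le n,\\
Ch_{n'-m},&n<m\le n'.
\end{cases}
\]
In the first case we used $\int D_m^2s_m\le\sup|D_m|\,(\int D_m^2)^{1/2}(\int s_m^2)^{1/2}$, and in the other two the bound on $\sup s_m$. Summing over $m$,
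\[
\left\|V_{n'}(n'\sfv+X')-V_n(n\sfv+X)\right\|_q^2\le Cd^{1/4}.
\]
As $q$ is arbitrary, Kolmogorov's criterion and \eqref{eq:mean} show that $\cZ^\kappa$ is tight for locally uniform convergence on $(0,\infty)\times\R$.

Let $\widetilde\cZ$ be a subsequential limit. By Lemma~\ref{lem:moments} and Fatou's lemma,
\begin{equation}\label{eq:L2}
\int\E\,\widetilde\cZ(t,X)^2\,\dd X\le Ct^{-1/2}
\end{equation}
on bounded time intervals.

\subsection{The martingale problem}
Fix a real $\varphi\in C_c^\infty(\R)$, and set
\[
\varphi_m=\varphi(\cdot-m\sfv),\qquad\psi_m(s)=\kappa\int e_\kappa(\tau-s)\varphi_m(\tau)\,\dd\tau=\varphi_m(s)+O(\kappa^{-1}).
\]
Define
\[
\sfM_n=\frac1\kappa\sum_{m\le n}\int\psi_m\,\dd\sfN_m,\qquad\mathsf Q_n=\frac1{\kappa^2}\sum_{m\le n}\int\psi_m^2\sigma_m^2 .
\]
By It\^o's isometry conditionally on $\mathcal G_{m-1}$, both $\sfM_n$ and $\sfM_n^2-\mathsf Q_n$ are $(\mathcal G_n)$-martingales. Lemma~\ref{lem:moments} with $q=4$ and \eqref{eq:BDG} give
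\begin{equation}\label{eq:UI}
\|\sfM_n\|_4^2+\|\mathsf Q_n\|_2\le C(n/\kappa^3)^{1/2}.
\end{equation}

Now test \eqref{eq:step} against $\varphi_n$. Taylor's formula gives, uniformly in $s$,
\[
\int\varphi_n(s+u)\,\nu(\dd u)=\varphi_{n-1}(s)+\kappa^{-3}\varphi_{n-1}''(s)+O(\kappa^{-4}).
\]
The source terms add up to $\kappa^{-1}\sum_{m\le n}\theta^m|g_m|^2\psi_m(0)$. When $n/\kappa^3$ has a positive limit, this sum tends to $\varphi(0)$. Since $\E\int F_m\le1$, we obtain
\begin{equation}\label{eq:Mn}
\sfM_n=\int\varphi_nF_n-\varphi(0)-\frac1{\kappa^3}\sum_{m<n}\int\varphi_m''F_m+o(1),
\end{equation}
with an error that tends to zero in $L^1$.

For $\mathsf Q_n$, note that $\sum_{m\le n}\E\int\sigma_m^2=O(\kappa^2)$. Replacing $\psi_m$ by $\varphi_m$ thus costs $O(\kappa^{-1})$ in $L^1$. The formula for $\sigma_m^2$ in \eqref{eq:Y} allows a summation by parts:
\[
\sum_{m\le n}\int\varphi_m^2\sigma_m^2=\int\varphi_n^2F_n^2+\sum_{m<n}\int\left(\varphi_m^2-\theta^2\varphi_{m+1}^2\right)F_m^2 .
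\]
Here $\varphi_m^2-\theta^2\varphi_{m+1}^2=2\kappa^{-1}\varphi_m^2+O(\kappa^{-2})$, because $\sfv\le\kappa^{-2}$. With $\E\int F_m^2\le Ch_m$ we arrive at
\begin{equation}\label{eq:Qn}
\mathsf Q_n=\frac2{\kappa^3}\sum_{m<n}\int\varphi_m^2F_m^2+o(1).
\end{equation}

The sums in \eqref{eq:Mn} and \eqref{eq:Qn} are Riemann sums with time step $2/\kappa^3$. Their terms with $m\le\varepsilon\kappa^3$ contribute $O(\varepsilon^{1/2})$ in $L^1$, so we can pass to the limit along the subsequence. The bound \eqref{eq:UI} preserves both martingale properties. Hence
\[
M_t(\varphi)=\int\varphi\,\widetilde\cZ(t,\cdot)-\varphi(0)-\frac12\int_0^t\!\!\int\varphi''\,\widetilde\cZ(s,\cdot)\,\dd s
\]
is a continuous martingale in the filtration of $\widetilde\cZ$, it starts from zero, and its bracket is $\int_0^t\!\int\varphi^2\widetilde\cZ(s,\cdot)^2\dd s$.

\subsection{Identification of the limit}
The rest is standard, see \cite{KS,BeGi}. The martingales $M(\varphi)$ define an orthogonal martingale measure $M$ with intensity $\widetilde\cZ^2\dd t\,\dd X$. With $\xi'$ an independent white noise,
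\[
\xi=\mathbf 1_{\{\widetilde\cZ\ne0\}}\widetilde\cZ^{-1}M+\mathbf 1_{\{\widetilde\cZ=0\}}\xi'
\]
is a white noise, and $M=\widetilde\cZ\xi$. The bound \eqref{eq:L2} permits the test functions $\sfp(t-s,\cdot)*\varphi$, which shows that $\widetilde\cZ$ is a mild solution of \eqref{eq:SHE}.

The solution $\cZ$ driven by the same noise also satisfies \eqref{eq:L2}, as one sees from its chaos expansion. Consequently $f(t)=\int\E(\cZ-\widetilde\cZ)^2(t,X)\dd X$ satisfies
\[
f(t)\le Ct^{-1/2},\qquad f(t)\le\int_0^t(t-s)^{-1/2}f(s)\,\dd s .
\]
Iteration gives $f=0$. So every subsequential limit has the law of $\cZ$, and Theorem~\ref{thm:matrix}(ii) is proved.\qed

\section{Proof of the remaining main results}\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:identity} and~\ref{thm:universal}}
Existence, uniqueness and the locally uniform convergence of the series follow from Propositions~\ref{prop:wellposed} and~\ref{prop:airy}. Both theorems will be deduced from the following continuity statement.

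\begin{prop}\label{prop:stability}
Under assumptions {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:universal}, the process $\sum_k|\gamma^N_k|^2\ee^{\ell^N_k}$ converges to $\sum_k|\gamma_k|^2\ee^{\ell_k}$ in the sense of finite-dimensional distributions on $I$.
\end{prop}

\begin{proof}
By Skorokhod's theorem we may assume that $\ell_k^N\to\ell_k$ uniformly on $I$ for all $k$, almost surely. Construct all flows from the same Gaussian vector at the left endpoint of $I$ and the same Brownian motions, independent of the environments. Let $\gamma^{N,M}$ and $\gamma^M$ be the truncations to $M$ curves. For fixed $M$ they solve finite linear systems with uniformly converging coefficients, so $\gamma^{N,M}(X)\to\gamma^M(X)$ in probability.

Let $\cE^N$ be the Dirichlet form of $\ell^N$. Only pairs $j<k$ with $j\le M$ contribute to $\cE^N_X(\chi^M)$. Those with $k\le M'$ converge uniformly on $I$. By \eqref{eq:ratetail} and (b), the integral of those with $k>M'$ tends to zero in probability as $N\to\infty$ and then $M'\to\infty$. Thus
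\[
\int_I\cE_X^N(\chi^M)\,\dd X\to\int_I\cE_X(\chi^M)\,\dd X\quad\text{in probability},
\]
and by \eqref{eq:energy} the limit tends to zero in probability as $M\to\infty$.

Apply Lemma~\ref{lem:trunc} to $\gamma^N$ and to $\gamma$, conditionally on the environments. Letting $N\to\infty$ and then $M\to\infty$, we get $\gamma_k^N(X)\to\gamma_k(X)$ in probability for each $k$ and $X$. Finally, the conditional mean of $\sum_{k>M}|\gamma_k^N(X)|^2\ee^{\ell_k^N(X)}$ is $\sum_{k>M}\ee^{\ell_k^N(X)}$, which is negligible by (b).
\end{proof}

We apply this to the matrix model. Take $N=\lfloor T\kappa^3\rfloor$, $\tau_0=N\sfv$, $a=\kappa+\frac12$, and
\[
\ell_k^N(X)=\lambda_k(\tau_0+X)-a(\tau_0+X)+N\log\theta+\frac T{12}.
\]
The flow depends only on the gaps of the environment. By Theorem~\ref{thm:matrix}(i),
\begin{equation}\label{eq:finiteidentity}
\ee^{T/12}\cZ^\kappa(2N/\kappa^3,\cdot)\overset{\mathrm{law}}=\sum_{k\le N}|\gamma_k^N|^2\ee^{\ell_k^N}\qquad\text{on }I .
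\end{equation}

Since $\sfv=(a^2-\frac14)^{-1}$ and $\theta=(a-\frac12)/(a+\frac12)$, we have $\sqrt{\tau_0}\,N^{-1/6}\to T^{1/3}$ and $\sqrt{N/\tau_0}-a\to0$. Moreover,
\[
2\sqrt{N\tau_0}-a\tau_0+N\log\theta=N\left(-\frac1{12a^3}+O(a^{-5})\right)\to-\frac T{12}.
\]
Assumption (a) now follows from (A1) and Brownian scaling.

For (b), the classical integral $\int\ee^{sx}\ai(x)^2\dd x=\ee^{s^3/12}/\sqrt{4\pi s}$ gives $\E\sum_k\ee^{s\fa_k}=\ee^{s^3/12}/\sqrt{4\pi s^3}$. Hence $\E\sum_k\ee^{\ell_k(X)}=\ee^{T/12}\sfp(2T,X)$. By \eqref{eq:finiteidentity} and \eqref{eq:mean}, $\E\sum_k\ee^{\ell^N_k(X)}$ converges to the same function, uniformly on $I$. Fatou's lemma for the first $M$ terms yields
\[
\limsup_{N\to\infty}\E\sum_{k>M}\ee^{\ell_k^N(X)}\le\E\sum_{k>M}\ee^{\ell_k(X)},
\]
and the same holds after integration over $I$. The right-hand sides tend to zero as $M\to\infty$, which proves (b).

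Now let $\kappa\to\infty$ in \eqref{eq:finiteidentity}. By Theorem~\ref{thm:matrix}(ii) and Proposition~\ref{prop:stability}, the two sides of \eqref{eq:identity} have the same finite-dimensional distributions. Both are continuous, and Theorem~\ref{thm:identity} follows. Combining it with Proposition~\ref{prop:stability} gives Theorem~\ref{thm:universal}.\qed

\subsection{Proof of Corollary~\ref{cor:laplace}}
Let $g=\gamma(X_1)$. By Proposition~\ref{prop:wellposed}, the right-hand side of \eqref{eq:identity} at $X_i$ is the Gaussian quadratic form $g^*\Pi(X_i)g$, and $g$ is independent of the operators $\Pi(X_i)$. The claim about their eigenvalues follows from $UU^*=I$. For a positive trace class operator $A$ we have $\E\,\ee^{-g^*Ag}=\det(I+A)^{-1}$, which gives the equality in \eqref{eq:laplace}. The inequality follows from $\det(I+A+A')\le\det(I+A)\det(I+A')$ for $A,A'\ge0$.\qed

\subsection{Proof of Theorem~\ref{thm:largetime}}\label{sec:prooflarge}
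Write $\alpha=T^{1/3}\ge1$ and $X=2\alpha^2x$. Under the coupling,
\begin{equation}\label{eq:DT}
\ee^{D_T(x)}=|\gamma_1(X)|^2+\sum_{k\ge2}|\gamma_k(X)|^2\ee^{\alpha(\cP_k(x)-\cP_1(x))}.
\end{equation}
For fixed $x$, this has the law of $\sum_kw_k\ee^{\alpha(\fa_k-\fa_1)}$, with standard exponential variables $w_k$ independent of each other and of $\fa$. Its logarithm lies between $\log w_1$ and $\log\sum_kw_k\ee^{\fa_k}-\fa_1$, and both bounds are integrable. This proves (i). Dominated convergence also gives $\E D_T(x)\to\E\log w_1$, which is minus Euler's constant.

For (ii), let $X_0=-2L\alpha^2$, $I=[X_0,-X_0]$ and $E_T=|\gamma_1(X_0)|^2$. Define the $T$-independent quantities
\[
\Gamma_k=\int_{-L}^L\sum_{j\ne k}\frac{\dd x}{4\sinh^2\frac{\cP_j(x)-\cP_k(x)}2}.
\]
By \eqref{eq:energy} with $T=1$, almost surely $\Gamma_k=O(k^3)$. The inequality $\sinh(\alpha u)\ge\ee^{(\alpha-1)u}\sinh u$, valid for $u\ge0$, gives
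\[
R_k\le2\alpha^2\Gamma_k,\qquad R_1\le2\alpha^2\ee^{-(\alpha-1)\delta}\Gamma_1 .
\]
For $k\ge2$ and $|x|\le L$ we also have $\ee^{\alpha(\cP_k-\cP_1)}\le\ee^{-(\alpha-1)\delta}\ee^{\cP_k-\cP_1}$. Combine these bounds with \eqref{eq:doob} and \eqref{eq:depth}. There is a finite random variable $C(\cP)$, which does not depend on $T$, such that
\begin{gather*}
\E\Big[\sup_I|\gamma_1-\gamma_1(X_0)|\;\Big|\;\cP\Big]\le C(\cP)\,\alpha^2\ee^{-\alpha\delta/2},\\
\E\Big[\sup_{|x|\le L}\sum_{k\ge2}|\gamma_k(2\alpha^2x)|^2\ee^{\alpha(\cP_k(x)-\cP_1(x))}\;\Big|\;\cP\Big]\le C(\cP)\,\alpha^4\ee^{-\alpha\delta}.
\end{gather*}
By Markov's inequality, with probability tending to one both suprema are at most $\ee^{-2\alpha\delta/5}$, and also $\alpha^{-1}\le E_T\le\alpha$. On this event \eqref{eq:DT} gives $\ee^{D_T(x)}/E_T=1+O(\alpha\ee^{-2\alpha\delta/5})$, uniformly for $|x|\le L$. Since $\delta>0$ almost surely and $2/5>1/3$, part (ii) follows.\qed

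\section{Two technical lemmas}\label{sec:technical}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The density $\pi_j$ is a mixture of Gamma densities with rate $\kappa$ and shape $J+1$, where $J$ is binomial with parameters $j$ and $1/(\kappa+1)$. Such a Gamma density is at most $C\kappa(J+1)^{-1/2}$, and
\[
\E(J+1)^{-1}\le\min\Big\{1,\frac{\kappa+1}{j+1}\Big\}.
\]
This gives $\pi_j\le Ch_j$.

Next, $\widehat\nu(\omega)=\theta+\theta/(\kappa+\ii\omega)$ and $\widehat\pi_j=\widehat\nu^{\,j}\,\kappa/(\kappa+\ii\omega)$. A direct computation shows that
\begin{equation}\label{eq:nuhat}
|\widehat\nu(\omega)|^2=1-\frac{(1-\theta^2)\omega^2}{\kappa^2+\omega^2}.
\end{equation}
With $(1-u)^j\le(1+ju)^{-1}$ we obtain
\[
|\widehat\pi_j(\omega)|^2\le\frac{\kappa^2}{\kappa^2+\omega^2+j(1-\theta^2)\omega^2},
\]
which is the second bound.

For the local limit theorem, remove from $\pi_j$ the term $J=0$. It is at most $\kappa\theta^j\le\kappa\ee^{-c\kappa^2}$. The remainder has Fourier transform $(\widehat\nu^{\,j}-\theta^j)\kappa/(\kappa+\ii\omega)$. By the moments of $\nu$, this transform times $\ee^{\ii\omega j\sfv}$ equals $\ee^{-j\omega^2/\kappa^3}+o(1)$, locally uniformly in $\omega$.

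It remains to control large $\omega$. For $|\omega|\le\kappa$, the transform is at most $\ee^{-c\omega^2}+\theta^j$ in modulus, by \eqref{eq:nuhat}. For $|\omega|>\kappa$ we have $\theta\le|\widehat\nu|\le\ee^{-c/\kappa}$ and $|\widehat\nu-\theta|\le|\omega|^{-1}$, so it is at most $j\kappa\ee^{-c\kappa^2}\omega^{-2}$. Fourier inversion completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
The solution of \eqref{eq:y} is
\[
y_n(\tau)=\ee^{B_n(\tau)/2}\Big(g_n+\int_0^\tau\ee^{-B_n(s)/2}\sum_{m<n}y_m(s)\,\dd\beta_{nm}(s)\Big).
\]
Given $\mathcal G_{n-1}$ and $B_n$, this is a rotation invariant complex Gaussian. So $Y_n(\tau)$ is conditionally exponential, with mean
\[
\theta^n\ee^{B_n(\tau)-(\kappa+\frac12)\tau}+\theta\int_0^\tau\ee^{B_n(\tau)-B_n(s)-(\kappa+\frac12)(\tau-s)}F_{n-1}(s)\,\dd s .
\]
Since $B_n$ is independent of $F_{n-1}$, Minkowski's inequality gives, for $\kappa\ge q$,
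\begin{equation}\label{eq:Ybound}
\|Y_n(\tau)\|_q\le C\theta^n\ee^{-\kappa\tau/2}+C\int_0^\tau\ee^{-\kappa(\tau-s)/2}\|F_{n-1}(s)\|_q\,\dd s .
\end{equation}
By induction on $n$, the quantities $x_n=\int f_n$ and $x_n^*=\sup f_n$ are finite, with $x_0=x_0^*=0$.

We have $\sigma_n^2\le2Y_nF_n$, so $s_n\le\kappa\|Y_n\|_q^2+\kappa^{-1}f_n$. Also $\theta^{2n}\le Ch_n^2/\kappa^2\le Ch_n/\kappa$. Squaring \eqref{eq:Ybound} and using Jensen's inequality, we get
\begin{equation}\label{eq:sbound}
\int s_n\le\frac C\kappa\left(h_n+x_n+x_{n-1}\right),\qquad\sup s_n\le\frac C\kappa\left(h_n^2+x_n^*+x_{n-1}^*\right).
\end{equation}
It thus suffices to prove $x_n\le Ch_n$ and $x_n^*\le Ch_n^2$.

From $h_{n-m}\le h_n(1+m/\kappa)^{1/2}$ and Lemma~\ref{lem:kernel}, we see that $\|A_n(\tau)\|_q$ is at most $Ch_n$ and that its integral is at most $C$. By \eqref{eq:mild} and \eqref{eq:BDG},
\begin{equation}\label{eq:frec}
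f_n(\tau)\le2\|A_n(\tau)\|_q^2+\frac C{\kappa^2}\sum_{m\le n}\int\pi_{n-m}(\tau-s)^2s_m(s)\,\dd s .
\end{equation}
Integrating over $\tau$ and using \eqref{eq:sbound},
\begin{equation}\label{eq:xrec}
x_n\le Ch_n+\frac C{\kappa^3}\sum_{m\le n}h_{n-m}\left(h_m+x_m+x_{m-1}\right).
\end{equation}

For $\Lambda\ge1$, splitting the sum at $m=n/2$ shows that
\begin{equation}\label{eq:weight}
\frac1{\kappa^3}\sum_{m\le n}\ee^{-\Lambda(n-m)/\kappa^3}h_{n-m}\frac{h_m}{h_n}\le C\left(\Lambda^{-1/2}+\kappa^{-2}\right).
\end{equation}
Let $x^\Lambda$ be the maximum of $\ee^{-\Lambda n/\kappa^3}x_n/h_n$ over $n\le t_*\kappa^3$. As $h_{m-1}\le2h_m$, the last two displays give
\[
x^\Lambda\le C+C\left(\Lambda^{-1/2}+\kappa^{-2}\right)(1+x^\Lambda).
\]
For a fixed large $\Lambda$ and all large $\kappa$ this implies $x^\Lambda\le C$, that is, $x_n\le Ch_n$.

Finally, take the supremum in \eqref{eq:frec}. For $m\le n/2$ we use $\pi_{n-m}^2\le Ch_n^2$ and the bound $\int s_m\le Ch_m/\kappa$ just proved. These terms contribute at most $Ch_n^2$. For $m>n/2$ we use $\int\pi_{n-m}^2\le Ch_{n-m}$ and \eqref{eq:sbound}. The result is
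\[
x_n^*\le Ch_n^2+\frac C{\kappa^3}\sum_{n/2<m\le n}h_{n-m}\left(h_m^2+x_m^*+x_{m-1}^*\right).
\]
In this range $h_m\le2h_n$. The same argument with \eqref{eq:weight}, applied to $x_n^*/h_n^2$, gives $x_n^*\le Ch_n^2$.
\end{proof}

\end{document}
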